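\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\uH}{\mathbb H}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Na}{\mathrm N\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corAA}{Corollary A$'$}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

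\begin{document}
\title[Geodesic restrictions of Hecke--Maass forms]
{Geodesic restrictions of Hecke--Maass forms and Reznikov's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reznikov conjectured that the restriction of a normalized Laplace
eigenfunction with eigenvalue $\mu$ to a closed geodesic on a compact
hyperbolic surface has $L^2$-norm $O(\mu^\eps)$. On compact arithmetic
surfaces we prove this bound, unconditionally and uniformly over all
unit geodesic segments, for all but $O(\log\log X)$ of the Hecke--Maass
forms with $\mu\le X$. On almost every geodesic it holds for the whole
sequence of forms. For every form, the square of the norm is
$O(\mu^{1/12+\eps})$ on any unit segment and $O(\mu^{1/28+\eps})$ on a
closed geodesic. We also treat geodesic circles. The proofs combine
amplification with a theorem of Linnik type for Hecke eigenvalues.
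\end{abstract}
\maketitle

\section{Introduction}

\subsection{Hecke--Maass forms}
Let $B$ be an indefinite quaternion division algebra over $\Q$, and let
$\CO\subset B$ be an Eichler order of reduced discriminant $q$. We
identify $B\otimes\R$ with $M_2(\R)$ and write $\CO(n)$ for the set of
elements of $\CO$ of determinant $n$. The group $\Gamma=\CO(1)$ is a
cocompact lattice in $G=SL_2(\R)$, and $Y=\Gamma\backslash\uH$ is a
compact arithmetic hyperbolic surface, possibly with cone points. The
Hecke operators
\[
T_nf(z)=n^{-1/2}\sum_{\alpha\in\Gamma\backslash\CO(n)}f(\alpha z),
\qquad (n,q)=1,
\]
are self-adjoint, commute with the Laplacian, and satisfy
$T_mT_n=\sum_{d\mid(m,n)}T_{mn/d^2}$.

Fix an orthonormal basis $\phi_0,\phi_1,\dots$ of $L^2(Y)$ made of joint
eigenfunctions, the Hecke--Maass forms. We write
$\mu_j=\frac14+t_j^2$ for the Laplace eigenvalues, in increasing order,
and $\lm_j(n)\in\R$ for the Hecke eigenvalues. By Weyl's law there are
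$\asymp X$ forms with $\mu_j\le X$. Implied constants may always depend
on $\CO$ and $\eps$.

\subsection{Restrictions to curves}
For a curve $\gamma$ in $Y$ put
\[
p^\gamma(\phi)=\int_\gamma|\phi|^2\,d\gamma .
\]
Reznikov \cite{Re} showed that on any compact hyperbolic surface
$p^\ell(\phi_j)\ll\mu_j^{1/4}$ for a closed geodesic $\ell$, and
$p^\sigma(\phi_j)\ll\mu_j^{1/6}$ for a geodesic circle $\sigma$. He
conjectured that both exponents can be replaced by an arbitrary
$\eps>0$ (Conjectures B and A of \cite{Re}, respectively).

\subsubsection{Geodesics}
Let $p^*(\phi)$ be the supremum of $p^\ell(\phi)$ over all geodesic
segments $\ell$ of length one. A closed geodesic of length $l$ satisfies
$p^\ell(\phi)\le(l+1)p^*(\phi)$. Our main result gives the conjectured
bound, for all geodesics at once, outside a doubly exponentially sparse
set of forms.

\begin{thmA}
For every $\eps>0$ there is a constant $C=C(\CO,\eps)$ such that, for
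every $X\ge2$, the bound
\begin{equation}\label{main}
p^*(\phi_j)\le\mu_j^{\eps}
\end{equation}
holds for all but at most $C$ of the forms with $X\le\mu_j\le X^2$. In
particular it fails for only $O(\log\log X)$ forms with $\mu_j\le X$, as
$X\to\infty$.
\end{thmA}

On a typical geodesic the possible exceptions do no harm.

\begin{corA}
Almost every geodesic of $Y$, with respect to Liouville measure, has the
following property. For each of its compact segments $\ell$ and each
$\eps>0$, we have $p^\ell(\phi_j)\ll_\ell\mu_j^\eps$ for all $j\ge1$.
\end{corA}

We also get the optimal bound for the mass in tubes. The case
$r=\mu_j^{-1/4}$ concerns the Kakeya--Nikodym norm.

\begin{corAA}
If $\phi_j$ satisfies \eqref{main} and $0<r\le1$, then the integral of
$|\phi_j|^2$ over the $r$-neighborhood of any unit geodesic segment is
$O(r\mu_j^\eps)$.
\end{corAA}

The next theorem has no exceptional forms and no exceptional geodesics.

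\begin{thmB}
For all $j\ge1$ we have
\begin{equation}\label{all}
p^*(\phi_j)\ll\mu_j^{\frac1{12}+\eps}.
\end{equation}
For every closed geodesic $\ell\subset Y$ and all $j\ge1$ we have
\begin{equation}\label{closed}
p^\ell(\phi_j)\ll_\ell\mu_j^{\frac1{28}+\eps}.
\end{equation}
\end{thmB}

\subsubsection{Geodesic circles}
For circles we do not reach the conjecture, but we divide the exponent
by four.

\begin{thmC}
Fix $\rho>0$ and $\eps>0$. For every $X\ge2$, all but $O_\rho(1)$ of the
forms with $X\le\mu_j\le X^2$ satisfy
\[
p^\sigma(\phi_j)\le\mu_j^{\frac1{24}+\eps}
\]
for every geodesic circle $\sigma\subset Y$ of radius $\rho$.
\end{thmC}

\subsection{The method}
We use the amplification method of Iwaniec and Sarnak \cite{IS}, as
adapted to geodesics by Marshall \cite{Ma}. Let $\phi$ have spectral
parameter $t$. Consider the part of its restriction whose frequencies
are at distance about $H$ from $t$, and put $R=(t/H)^{1/2}$. This part
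comes from waves that meet the geodesic at an angle about $1/R$, and
local analysis bounds its mass by $R$. An ideal amplifier of length $M$
gains a factor $M$. We show that the Hecke returns of a tube of width
$1/R$ allow exactly the length $M=R$, so that gain and loss cancel at
every scale. The result is the inequality
\begin{equation}\label{basic}
p^*(\phi)\ll t^\eps\max_{1\le M\le\sqrt t}\frac M{S(M)},\qquad
S(M)=\sum_{\substack{m\le M,\ (m,q)=1\\ m\ \rm squarefree}}\lm(m)^2 ,
\end{equation}
valid for every form. We count returns on average over the multiples of
a given integer. This permits a Schur test, and so \eqref{basic} needs
no bound towards the Ramanujan conjecture.

One expects $S(M)\gg Mt^{-\eps}$. This can fail only if $\lm(p)$ is
small on average over a long range of small primes. The adjoint lifts of
such forms all correlate with the M\"obius function, while
Rankin--Selberg theory makes them nearly orthogonal to each other. Hence
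only boundedly many of them have eigenvalue between $X$ and $X^2$.

For an arbitrary form we amplify with squares of primes, and bound the
mass at scale $H$ by $t^\eps(t/H)^{1/6}$. On a closed geodesic,
Waldspurger's formula and the symmetric fourth power lift give the
complementary bound $t^\eps H^{1/8}$.

\subsection{Remarks}

1. The exponents $1/4$ and $1/6$ hold on all compact surfaces and are
sharp on the sphere \cite{BGT}. For general negatively curved surfaces
the known gains are logarithmic; see \cite{BS}, \cite{Pa}.

2. In our setting Marshall \cite{Ma} proved
$p^*(\phi_j)\ll\mu_j^{3/14+\eps}$. Bourgain's inequality \cite{Bo} and
the $L^4$-bound of Humphries and Khan \cite{HK} together give the
exponent $11/76$. Marshall also obtained the exponent $1/8$ by assuming
both the Ramanujan conjecture and a lower bound for sums of $|\lm(p)|$.
His conditional argument already uses an amplifier of length $R$, and
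Lemma \ref{local} below is a version of his local estimates. He applies
the frequency-dependent local bound and the amplifier in separate
ranges. We apply them together, and count the returns differently.
Related microlocal estimates appear in the work of Hou and Huang
\cite{HH}.

3. On the modular surface, Ghosh, Reznikov and Sarnak \cite{GRS} proved
the bound $\mu^\eps$ on the imaginary axis by means of the Fourier
expansion at the cusp. For closed geodesics of fundamental discriminant
on that surface, Abou Ali \cite{AA}, following a suggestion of Sarnak,
obtained the exponent $7/64$, and $\eps$ under the Ramanujan conjecture.
Section \ref{s-closed} follows this approach, with an eighth moment in
place of the pointwise bound for Hecke eigenvalues.

4. Section \ref{s-lac} is modeled on Linnik's theorem on the least
quadratic non-residue and on its automorphic version due to Duke and
Kowalski \cite{DK}. Selberg weights are used in the same way in
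\cite{BTZ} and \cite{TZ}; we include a proof of the statement that we
need. Jung \cite{Ju} used better amplifiers for almost all forms in the
sup-norm problem, with an exceptional set of polynomial size.

5. We do not prove that the exceptional set in Theorem A is finite, and
our method says nothing about non-arithmetic surfaces. By Section
\ref{s-lac} and the explicit formula, the set would be finite if the
functions $L(s,\Ad\pi_j)$ had a common zero-free half-plane
$\re s>1-c$.

\medskip
Section \ref{s-rep} collects the background and sets up amplification.
In Section \ref{s-geo} we prove \eqref{basic} and \eqref{all}. Theorem A
and its corollaries are proved in Section \ref{s-lac}, the bound
\eqref{closed} in Section \ref{s-closed}, and Theorem C in Section
\ref{s-circ}.

\section{Representation theory and amplification}\label{s-rep}

When discussing one form we drop the index $j$ and assume that $t$ is
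real and large. A quantity is \emph{negligible} if it is $O_N(t^{-N})$
for every $N$. We write $d(n)$ for the divisor function and
$\hat f(\om)=\int f(s)e^{-i\om s}ds$.

\subsection{Automorphic representations}\label{facts}
For $j\ge1$ the adelic lift of $\phi_j$ generates an irreducible
representation of $B_\A^\times/\A^\times$. Its Jacquet--Langlands
transfer $\pi_j$ is a cuspidal representation of $PGL_2(\A)$ of
conductor dividing $q$. We use the following standard facts.

(i) At a prime ramified in $B$, the representation $\pi_j$ is a twist of
the Steinberg representation. Hence $\Ad\pi_j$ and $\sym^4\pi_j$ are
self-dual cuspidal representations of $GL_3$ and $GL_5$ (\cite{GJ},
\cite{Ki}, \cite{KS}). By \cite[Theorem 4.1.2]{Ra}, $\Ad\pi_j$
determines $\pi_j$ up to a twist, which here must be quadratic and
unramified outside $q$. So a given adjoint lift comes from $O(1)$
indices $j$.

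(ii) For $p\nmid q$ we have $\lm(p)=\alpha_p+\alpha_p^{-1}$, where
$\alpha_p$ is real or of modulus one, and
$|\alpha_p|^{\pm1}\le p^{7/64}$ (Kim and Sarnak, see \cite{Ki}).

(iii) Let $\Pi,\Pi'$ be two adjoint lifts, or two symmetric fourth power
lifts, of forms with $1\le t_j\le T$, where $T\ge2$. Let
$L^q(s,\Pi\times\Pi')$ be the Rankin--Selberg $L$-function without its
factors at $p\mid q$. It converges absolutely for $\re s>1$. It is
holomorphic for $\re s\ge\frac12$, except for a simple pole at $s=1$ when
$\Pi\simeq\Pi'$. In this half-plane
\[
(s-1)L^q(s,\Pi\times\Pi')\ll(T|s|)^{C_0}
\]
with an absolute constant $C_0\ge1$. The Dirichlet series
$\log L^q(s,\Pi\times\Pi)$ has non-negative coefficients, and the
Hadamard factorization gives
\begin{equation}\label{logder}
-\frac{(L^q)'}{L^q}\Big(1+\frac1{\log T},\Pi\times\Pi\Big)\ll\log T.
\end{equation}
See \cite[Chapter 5]{IK}.

Define a completely multiplicative function $A$ by
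$A(p)=\max|\alpha_p|^{\pm1}$ for $p\nmid q$ and $A(p)=p^{7/64}$ for
$p\mid q$. Then $|\lm(n)|\le d(n)A(n)$. The next lemma is needed only in
Sections \ref{s-closed} and \ref{s-circ}. Its proof uses a device of
Iwaniec \cite{Iw2}.

\begin{lem}\label{eighth}
For $Z\ge1$ we have $\sum_{n\le Z}A(n)^8\ll t^\eps Z^{1+\eps}$.
\end{lem}

\begin{proof}
Let $\Pi=\sym^4\pi$, $s>1$ and $p\nmid q$. The Euler factor of
$L^q(s,\Pi\times\Pi)$ at $p$ is at least one. If $A(p)>1$, its $25$
parameters are positive and the largest is $A(p)^8<p$, so the factor is
at least $(1-A(p)^8p^{-s})^{-1}$. Hence
$\sum A(n)^8n^{-s}\ll\zeta(s)L^q(s,\Pi\times\Pi)$. By (iii), the sum
$\Sigma(Z)$ in the lemma is $O(t^{C_0}Z^{1+\eps})$. Complete
multiplicativity now gives
\[
\Sigma(Z)^k\ll_kZ^{k\eps}\Sigma(Z^k)\ll t^{C_0}Z^{k(1+2\eps)}.
\]
Take $k$-th roots with $k$ large.
\end{proof}

\subsection{The principal series}
For $z\in\uH$ and $v=(v_1,v_2)\in\R^2\setminus0$ put
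\[
\CP(z,v)=\frac{\operatorname{Im}z}{|v_1-v_2z|^2}.
\]
Then $\CP(xz,xv)=\CP(z,v)$ for $x\in G$. For real $r$ the function
$\CP(z,\cdot)^{1/2+ir}$ is homogeneous of degree $-1-2ir$. On such
functions $G$ acts unitarily for the $L^2$-norm on the circle
$v_\theta=(\cos\theta,\sin\theta)$. The spherical function is the matrix
coefficient
\[
\varphi_r({\rm d}(z,w))=\frac1{2\pi}\int_0^{2\pi}
\CP(z,v_\theta)^{\frac12+ir}\CP(w,v_\theta)^{\frac12-ir}d\theta ,
\]
where ${\rm d}$ is the hyperbolic distance. It is even in $r$.

Fix an even function $h_0$, non-negative on $\R$, with $h_0(0)=1$ and
$\hat h_0\in C_c^\infty((-\frac12,\frac12))$. Put
$h(r)=(h_0(r-t)+h_0(r+t))^2$. Then $h\ge0$ on $\R\cup i\R$ and
$h(t)\ge1$. The point-pair invariant with Selberg transform $h$ is
\[
\CK(z,w)=\frac1{4\pi}\int_\R h(r)\varphi_r({\rm d}(z,w))\,
r\tanh(\pi r)\,dr,
\]
and it vanishes for ${\rm d}(z,w)>1$ (see \cite{Iw1}).

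Let $\nu$ be a complex measure supported in a fixed compact subset of
$\uH$. For $x\in G$ define
\begin{gather*}
I(x)=\iint\CK(z,xw)\,d\nu(z)\,d\bar\nu(w),\qquad
F_r(v)=\int\CP(z,v)^{\frac12+ir}d\nu(z),\\
\CM_r(x)=\int_0^{2\pi}F_r(xv_\theta)\overline{F_r(v_\theta)}\,d\theta .
\end{gather*}
Then $I(x)=0$ unless $\|x\|\ll1$, where $\|x\|$ is the largest absolute
value of an entry of $x$. Since $\varphi_r$ is even in $r$, for
\emph{either} choice of sign we have
\begin{equation}\label{Ispec}
I(x)=\frac1{4\pi^2}\int_{\pm r>0}h(r)\CM_r(x)\,r\tanh(\pi r)\,dr .
\end{equation}
By unitarity $|I(x)|\le I(e)$, where $e$ is the identity of $G$.

\subsection{The amplified inequality}
Fix a compact set $\Omega\subset G$ with $\Gamma\Omega=G$, and let
$g\in\Omega$. The pre-trace formula reads
\[
\sum_jh(t_j)\lm_j(n)\overline{\phi_j(gz)}\phi_j(gw)
=\frac1{2\sqrt n}\sum_{\alpha\in\CO(n)}\CK(gz,\alpha gw).
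\]
Let $(\beta_m)$ be a finite real sequence supported on integers prime to
$q$, and write
\begin{equation}\label{yn}
\Big(\sum_m\beta_mT_m\Big)^2=\sum_ny_nT_n,\qquad
y_n=\sum_d\sum_{ac=n}\beta_{da}\beta_{dc}.
\end{equation}
Multiply the pre-trace formula by $y_n$, sum over $n$, and integrate
against $d\nu(z)d\bar\nu(w)$. All spectral terms are then non-negative.
Keeping only the term of $\phi$, we obtain
\begin{equation}\label{amp}
\Big|\sum_m\beta_m\lm(m)\Big|^2\Big|\int\phi(gw)\,d\bar\nu(w)\Big|^2
\le\sum_n\frac{|y_n|}{\sqrt n}\sum_{\alpha\in\CO(n)}
\Big|I\Big(\frac{g^{-1}\alpha g}{\sqrt n}\Big)\Big| .
\end{equation}
When $\beta$ is supported at $m=1$ this is the local bound
\begin{equation}\label{triv}
\Big|\int\phi(gw)\,d\bar\nu(w)\Big|^2\ll I(e).
\end{equation}

\section{Geodesics and Hecke returns}\label{s-geo}

Fix an even function $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le1$
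and $\chi=1$ on $[-\frac12,\frac12]$. Put $\phi_g(s)=\phi(g\cdot ie^s)$,
so that $p^*(\phi)\le\sup_{g\in\Omega}\|\chi\phi_g\|_2^2$. Let $H$ run
over the powers of two with $1\le H\le t$, and set
\[
J_1=\{\om:|\om-t|\le1\},\qquad
J_H=\{\om:H/2<|\om-t|\le H\}\quad(H\ge2).
\]
We shall estimate
\[
E_H(g)=\int_{J_H}|\widehat{\chi\phi_g}(\om)|^2d\om
\]
in terms of $R=(t/H)^{1/2}$. We test against $u\in L^2(\R)$ with
$\|u\|_2=1$. Throughout this section $\nu$ is the image of
$\chi(s)u(s)\,ds$ under $s\mapsto ie^s$.

\subsection{Spectral density}
A beta integral gives the spectral density of the spherical vector along
a geodesic (compare \cite[Section 4.1]{Re}). Together with Stirling's
formula it yields
\begin{equation}\label{density}
\hat\varphi_r(\om)=
\frac{\big|\Gamma(\frac14+\frac{i(r+\om)}2)
\Gamma(\frac14+\frac{i(r-\om)}2)\big|^2}{2\pi|\Gamma(\frac12+ir)|^2}
\ll\prod_\pm(1+|r\pm\om|)^{-\frac12}.
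\end{equation}
The function $h$ decays rapidly away from $\pm t$. Hence the Fourier
transform of $s\mapsto\CK(i,ie^s)$ is $O(m(\om))$, where
$m(\om)=t\prod_\pm(1+|t\pm\om|)^{-1/2}$. Since
$m(\om+\om')\le(1+|\om'|)m(\om)$, convolution with $\hat\chi$ is bounded
on $L^2(m(\om)d\om)$, uniformly in $t$. Therefore
\begin{equation}\label{Ie}
I(e)\ll\int|\hat u(\om)|^2m(\om)\,d\om .
\end{equation}

Outside the sets $\pm J_H$ we have $m\ll1$. By \eqref{triv} and duality,
these frequencies contribute $O(1)$ to $\|\chi\phi_g\|_2^2$. Reversing
the geodesic exchanges $J_H$ and $-J_H$. So if $g'$ describes the
reversed segment, then
\begin{equation}\label{decomp}
\|\chi\phi_g\|_2^2\ll1+\sum_H\big(E_H(g)+E_H(g')\big).
\end{equation}

\begin{lem}\label{local}
Let $\hat u$ be supported in $J_H$, let $0<\eps<\frac1{10}$, and put
$\Delta=t^\eps/R$. Then $I(x)\ll R$ for all $x\in G$. Moreover $I(x)$ is
negligible unless $|x_{12}|\ll\Delta$ and $|x_{21}|\ll\Delta$.
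\end{lem}

\begin{proof}
The first claim follows from \eqref{Ie}. For the second we may assume
$\|x\|\ll1$ and $\Delta\le\frac12$. For $|v|\asymp1$ we have
$F_r(v)\ll1$ and
\[
F_r(v)=\frac1{2\pi}\int_{J_H}\hat u(\om)\int\chi(s)e^{\psi(s)/2}
e^{i(\om s+r\psi(s))}\,ds\,d\om,
\]
where $\psi(s)=-\log(v_1^2e^{-s}+v_2^2e^s)$. Note that
\[
1+\psi'=2v_1^2e^{-s+\psi},\qquad 1-\psi'=2v_2^2e^{s+\psi}.
\]

Use \eqref{Ispec} with $r>0$. Only $|r-t|\le t^\eps$ matters. The
derivative of the phase is $\om-r+r(1+\psi')$, and
$|\om-r|\le2t^\eps H$. If $|v_1|\ge\Delta$, then
$tv_1^2\ge t^{2\eps}H$. So the derivative is $\asymp tv_1^2$, and the
higher derivatives are $O(tv_1^2)$. Integration by parts shows that
$F_r(v)$ is negligible. Thus $I(x)$ is negligible unless some unit
vector $v$ satisfies $|v_1|<\Delta$ and
$|x_{11}v_1+x_{12}v_2|<\Delta$. This forces $|x_{12}|\ll\Delta$.

Now use \eqref{Ispec} with $r<0$. The derivative of the phase is
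$\om-|r|+|r|(1-\psi')$. The same argument, with $v_2$ in place of $v_1$,
shows that $I(x)$ is negligible unless $|x_{21}|\ll\Delta$.
\end{proof}

\subsection{Counting returns}
Let $\CN(n)$ be the number of $\alpha\in\CO(n)$ for which
$x=g^{-1}\alpha g/\sqrt n$ satisfies $\|x\|\le C$ and
$|x_{12}|,|x_{21}|\le C\Delta$, where $C$ is a large fixed constant.
Suppose that $\beta$ is supported on $m\le t$. Then \eqref{amp}, Lemma
\ref{local} and duality give
\begin{equation}\label{ampgeo}
\Big|\sum_m\beta_m\lm(m)\Big|^2E_H(g)\ll
R\sum_d\sum_{a,c}|\beta_{da}\beta_{dc}|\frac{\CN(ac)}{\sqrt{ac}} .
\end{equation}
There are only polynomially many negligible terms, and they have been
absorbed in the terms with $a=c=1$.

\begin{lem}\label{count}
Let $Z\ge1$ and let $a$ be squarefree. Uniformly in $g\in\Omega$,
\begin{align}
\sum_{n\le Z^2,\ a\mid n}\CN(n)&\ll
d(a)\Big(1+\frac Za\Big)Z(1+\Delta Z)^2,\label{count1}\\
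\sum_{k\le Z}\CN(k^2)&\ll Z^{1+\eps}(1+\Delta Z)^2.\label{count2}
\end{align}
\end{lem}

\begin{proof}
An element $\alpha$ is determined by its trace $\tau\in\Z$ and by the
traceless element $\alpha_0=2\alpha-\tau\in\CO$. They satisfy
\[
4\det\alpha=\tau^2+\det\alpha_0 .
\]
For the elements being counted we have $|\tau|\ll Z$. The three
independent entries of $g^{-1}\alpha_0g$ lie in a box with sides $O(Z)$,
$O(\Delta Z)$, $O(\Delta Z)$. As $\Omega$ is compact, distinct points of
$g^{-1}\CO g$ are at distance $\gg1$. So there are
$O(Z(1+\Delta Z)^2)$ choices for $\alpha_0$.

In \eqref{count1}, the congruence $\tau^2\equiv-\det\alpha_0\pmod a$
puts $\tau$ in at most $d(a)$ classes modulo $a$.

In \eqref{count2} we have $(2k-\tau)(2k+\tau)=\det\alpha_0$. If
$\alpha_0\ne0$, this integer is non-zero because $B$ is a division
algebra, and there are $O(Z^\eps)$ pairs $(k,\tau)$. The case
$\alpha_0=0$ contributes $O(Z)$.
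\end{proof}

The factorization used for square determinants is familiar from the
sup-norm problem; see \cite{HT}.

\subsection{The basic inequality}

\begin{thm}\label{key}
For $1\le M\le t$ we have, uniformly in $g$ and $H$,
\[
S(M)\,E_H(g)\ll t^\eps\Big(R+\frac{M^2}R\Big).
\]
Consequently \eqref{basic} holds.
\end{thm}

\begin{proof}
Let $1\le M'\le M$. Take $\beta_m=\lm(m)$ for squarefree
$m\in(M'/2,M']$ prime to $q$, and $\beta_m=0$ otherwise. For given $d$,
both $a$ and $c$ in \eqref{ampgeo} lie in $(Z/2,Z]$, where $Z=M'/d$. By
\eqref{count1}, each squarefree $a$ in this range satisfies
\[
\sum_{Z/2<c\le Z}\frac{\CN(ac)}{\sqrt{ac}}\ll d(a)(1+\Delta M)^2 .
\]
Use $2|\beta_{da}\beta_{dc}|\le\beta_{da}^2+\beta_{dc}^2$ and the
symmetry in $a$ and $c$. The right side of \eqref{ampgeo} is then
\[
\ll R(1+\Delta M)^2\sum_md(m)^2\beta_m^2 .
\]
The left side equals $(\sum\beta_m^2)^2E_H(g)$. Hence
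$E_H(g)\sum\beta_m^2\ll t^{3\eps}(R+M^2/R)$. Summing over
$M'=M,M/2,M/4,\dots$ proves the first claim. For the second, take $M=R$
and use \eqref{decomp}.
\end{proof}

\subsection{Proof of the first part of Theorem B}

\begin{prop}\label{sq}
Uniformly in $g$ and $H$ we have $E_H(g)\ll t^\eps(t/H)^{1/6}$.
\end{prop}

\begin{proof}
Put $L=qR^{2/3}$. Let $p$ run over the primes in $(L,2L]$, and let
$N\gg L/\log L$ be their number. We must show that
$E_H(g)\ll t^\eps R/L$.

If $\sum\lm(p)^2\ge N/2$, this follows from Theorem \ref{key} with
$M=2L\ll R$.

Otherwise $|\sum\lm(p^2)|\ge N/2$, because $\lm(p^2)=\lm(p)^2-1$. Let
$\beta$ be the indicator function of the numbers $p^2$. The sum on the
right of \eqref{ampgeo} is
\[
N\CN(1)+\sum_p\frac{\CN(p^2)}p+\sum_{p,p'}\frac{\CN((pp')^2)}{pp'} .
\]
By \eqref{count2} this is $\ll L+t^\eps(1+\Delta L^2)^2\ll t^{3\eps}L$,
since $L^4/R^2\asymp L$. Thus $N^2E_H(g)\ll t^{3\eps}RL$, as required.
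\end{proof}

By \eqref{decomp} we get $p^*(\phi)\ll t^{1/6+\eps}$, which is
\eqref{all}.\qed

\section{Lacunary forms}\label{s-lac}

For $P\ge q$, call $\phi$ \emph{$P$-lacunary} if
\[
\sum_{P<p\le P^2}\frac{\lm(p)^2}p<\frac14 .
\]
The expected value of this sum is $\log2+o(1)$. In this section we fix
$0<\eta<1$, let $T$ be large in terms of $\eta$, and put $P=T^\eta$.
Implied constants may depend on $\eta$.

\subsection{Amplifiers of every length}

\begin{lem}\label{thick}
If $\phi$ is not $P$-lacunary, then $S(M)\gg MT^{-3\eta}$ for
$1\le M\le T$.
\end{lem}

\begin{proof}
There is $Q\in[P,P^2]$ with
$\Sigma=\sum_{Q<p\le2Q}\lm(p)^2\gg Q/\log T$. Let $k\ge0$ be the largest
integer with $(2Q)^k\le M$, so that $k\le1/\eta$. Each term of $\Sigma$
is $O(Q^{7/32})$, so removing any $k$ terms leaves at least $\Sigma/2$.
The products of $k$ distinct primes from $(Q,2Q]$ therefore give
\[
S(M)\ge\frac{(\Sigma/2)^k}{k!}\gg\frac{(2Q)^k}{(\log T)^{k}}
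\ge\frac M{2P^2(\log T)^{k}} .\qedhere
\]
\end{proof}

\subsection{A theorem of Linnik type}

\begin{prop}\label{linnik}
The number of $P$-lacunary forms with $1\le t_j\le T$ is $O(1)$.
\end{prop}

\begin{proof}
By fact (i) of Section \ref{facts}, it suffices to bound the number $J$
of distinct adjoint lifts $\Pi_1,\dots,\Pi_J$ of these forms. Weyl's law
gives $J\ll T^2$. Let $a_i$ be the multiplicative function, supported on
squarefree integers prime to $q$, whose value at $p$ is the $p$-th
coefficient of $\Pi_i$. Thus $a_i(p)=\lm(p)^2-1$ for the corresponding
form.

\emph{Step 1: orthogonality.} For squarefree $d$ prime to $q$,
\[
\sum_{n\equiv0\,(d)}\frac{a_i(n)a_j(n)}{n^s}
=\frac{a_i(d)a_j(d)}{d^s}\prod_{p\nmid dq}
\Big(1+\frac{a_i(p)a_j(p)}{p^s}\Big).
\]
The parameters of $\Pi_i\times\Pi_j$ at $p\nmid q$ have modulus at most
$p^{7/16}$. Hence the quotient of this series by
$L^q(s,\Pi_i\times\Pi_j)$ has Euler factors $1+O(p^{7/8-2\re s})$ for
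$p\nmid dq$, and $O(p^{7/16-\re s})$ for $p\mid d$. The quotient is
therefore holomorphic and uniformly bounded for $\re s\ge31/32$. For a
fixed $W\in C_c^\infty((0,\infty))$ and $Z\ge1$, Mellin inversion and
fact (iii) give
\begin{equation}\label{RS}
\frac1Z\sum_{n\equiv0\,(d)}a_i(n)a_j(n)W\Big(\frac nZ\Big)
=\delta_{ij}\,r_i\kappa_i(d)\int W+O(T^{C_0}Z^{-1/32}).
\end{equation}
Here $r_i\ge0$ is the residue of $\sum a_i(n)^2n^{-s}$ at $s=1$, and
\[
\kappa_i(d)=\prod_{p\mid d}\frac{a_i(p)^2}{p+a_i(p)^2}.
\]

\emph{Step 2: sieve weights.} Put $D=2T^{64C_0}$. Let $G_i\ge1$ be the
sum of $a_i(d)^2/d$ over the $d\le D$ having no prime factor larger than
$P$. Note that $\kappa_i(p)/(1-\kappa_i(p))=a_i(p)^2/p$. Selberg's sieve
\cite[Section 6.5]{IK} supplies real weights $w_i(d)$, supported on
those of these $d$ with $a_i(d)\neq0$, such that
\[
w_i(1)=1,\qquad|w_i(d)|\le1,\qquad
\sum_{d,d'}w_i(d)w_i(d')\kappa_i([d,d'])=1/G_i .
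\]
We claim that
\begin{equation}\label{res}
r_i/G_i\ll1/\log T .
\end{equation}
Apply \eqref{RS} with $i=j$, $d=1$ and a non-zero $W\ge0$ supported in
$(1,2)$. Summing over the powers of two $Z\in[T^{32C_0},T^{64C_0}]$, we
find
\[
r_i\log T\ll\sum_{n\le D}\frac{a_i(n)^2}n
\le G_i\exp\Big(\sum_{P<p\le D}\frac{a_i(p)^2}p\Big).
\]
By \eqref{logder} and the positivity of the coefficients,
\[
\sum_{P<p\le D}\frac{a_i(p)^2}p\ll\frac1{\log P}
\sum_p\frac{a_i(p)^2\log p}{p^{1+1/\log T}}\ll1 .
\]
This proves \eqref{res}.

\emph{Step 3: an upper bound.} Choose an even integer $k$, depending
only on $\eta$, with $P^{k/32}\ge D^2T^{C_0+3}$. Let $\CA$ be the set of
products of $k$ distinct primes from $(P,P^2]$. The function
\[
b_i(n)=a_i(n)\sum_{d\mid n}w_i(d)
\]
agrees with $a_i$ on $\CA$. Take $W\ge0$ with $W\ge1$ on $[1,2]$. For
$Z\ge P^k$, expanding the square and using \eqref{RS} and \eqref{res}
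gives
\[
\frac1Z\sum_n\Big(\sum_{i=1}^Jb_i(n)\Big)^2W\Big(\frac nZ\Big)
\ll\frac J{\log T}+J^2D^2T^{C_0}Z^{-1/32}\ll\frac J{\log T}.
\]
The set $\CA$ is covered by $O(\log T)$ intervals $[Z,2Z]$ with
$Z\ge P^k$. Hence
\begin{equation}\label{upper}
\sum_{n\in\CA}\frac1n\Big(\sum_{i=1}^Ja_i(n)\Big)^2\ll J .
\end{equation}

\emph{Step 4: a lower bound.} Fix $i$ and put $x_p=a_i(p)/p$ for
$P<p\le P^2$. Lacunarity and Mertens' theorem give $\sum x_p\le-\frac13$
and $\sum|x_p|\le1$. Fact (ii) gives $\sum x_p^2=o(1)$. Since $k$ is
even,
\[
k!\sum_{n\in\CA}\frac{a_i(n)}n
=\Big(\sum x_p\Big)^k+O_k\Big(\sum x_p^2\Big)\ge3^{-k}-o(1).
\]
Sum this over $i$. The Cauchy--Schwarz inequality, \eqref{upper} and
$\sum_{n\in\CA}1/n\le1$ give $J\ll J^{1/2}$. Thus $J\ll1$.
\end{proof}

\subsection{Proof of Theorem A}
We may assume that $\eps<1$ and that $X$ is large. Take $T=X$ and
$\eta=\eps/5$. The forms with $X\le\mu_j\le X^2$ have $1\le t_j\le T$,
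and by Proposition \ref{linnik} only $O(1)$ of them are $P$-lacunary.
For the others, \eqref{basic} and Lemma \ref{thick} give
$p^*(\phi_j)\ll X^{4\eta}$. For large $X$ this implies
$p^*(\phi_j)\le X^{\eps}\le\mu_j^\eps$. Finally, $[2,X]$ is covered by
$O(\log\log X)$ intervals of the form $[X',X'^2]$.\qed

\subsection{Proof of the corollaries}
Fix $\eps>0$ and let $\mathcal E$ be the set of $j\ge1$ violating
\eqref{main}. Theorem A gives
$\sum_{j\in\mathcal E}\mu_j^{-\eps}<\infty$. The Liouville average of
$p^\ell(\phi_j)$ over unit segments $\ell$ is $1/{\rm vol}(Y)$. So the
segments with $p^\ell(\phi_j)>\mu_j^\eps$ form a set of measure
$O(\mu_j^{-\eps})$, and this set is empty for $j\notin\mathcal E$. By
the Borel--Cantelli lemma almost every segment lies in only finitely
many of these sets. Taking countably many $\eps$, and all translates by
integer times of the geodesic flow, we obtain Corollary A.

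The $r$-neighborhood of $\{ie^s:|s|\le\frac12\}$ lies in a region
$|x|\ll r$, $|\log y|\le2$ of $\uH$. This region is a union of vertical
geodesic segments, so its image under $g$ carries mass
$O(rp^*(\phi))$. This proves Corollary A$'$.\qed

\section{Restriction to closed geodesics}\label{s-closed}

Let $s\mapsto g\cdot ie^s$ parametrize a closed geodesic $\ell$ of length
$l$. In this section constants may depend on $g$. There is a hyperbolic
element $\gamma\in\Gamma$ with $\gamma=\iota(l)$, where
$\iota(s)=g\,{\rm diag}(e^{s/2},e^{-s/2})g^{-1}$. Write
\[
\phi_g(s)=\sum_{\om\in(2\pi/l)\Z}c(\om)e^{i\om s}.
\]

\begin{prop}\label{wald}
For $H\le t/4$ we have $\sum_{\om\in J_H}|c(\om)|^2\ll t^\eps H^{1/8}$.
\end{prop}

\subsection{Periods and $L$-values}
Let $K=\Q(\gamma)\subset B$, a real quadratic field. Let $\Xi$ be the
character group of the compact group
\[
\mathcal C=K^\times\A^\times\backslash\A_K^\times/
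(\A_{K,f}^\times\cap\widehat\CO^\times).
\]
The image of $\iota(\R)\subset K_\infty^\times$ in $\mathcal C$ is a
circle of finite index. Hence $\Xi$ is finitely generated of rank one,
and the homomorphism $\xi\mapsto\om(\xi)$ defined by
$\xi(\iota(s))=e^{i\om(\xi)s}$ has finite kernel.

Let $\Phi$ be the adelic lift of $\phi$. Denote by ${\rm Per}(\xi)$ the
Fourier coefficients of the function $y\mapsto\Phi(yg)$ on $\mathcal C$.
Then $c(\om)$ is the sum of the $O(1)$ numbers ${\rm Per}(\xi)$ with
$\om(\xi)=\om$.

Let $\pi_K$ be the base change of $\pi$. Waldspurger's formula
\cite[Proposition 7]{Wa} states that, for a finite set of primes
$\mathcal S$ and a constant $c_\ell$ depending only on $\CO$ and $\ell$,
\[
|{\rm Per}(\xi)|^2=c_\ell\,
\frac{L^{\mathcal S}(\frac12,\pi_K\otimes\xi)}{L^{\mathcal S}(1,\Ad\pi)}
\,I_\infty I_{\mathcal S}.
\]
Here $I_\infty$ and $I_{\mathcal S}$ are the integrals, against
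$\bar\xi$, of the normalized local matrix coefficients of
$\Phi(\cdot\,g)$ over $K_\infty^\times/\R^\times$ and
$\prod_{p\in\mathcal S}K_p^\times/\Q_p^\times$.

The element ${\rm diag}(-1,1)$ acts on the spherical vector by a sign,
so $I_\infty\ll\hat\varphi_t(\om(\xi))$. The local vectors at
$\mathcal S$ are fixed by a given open compact subgroup, and their
representations have exponent at most $7/64<1/2$. Hence $I_{\mathcal S}$
is bounded, as are the omitted Euler factors and their inverses. We also
have $L(1,\Ad\pi)\gg t^{-\eps}$ by \cite{HL}, and
$L(\frac12,\pi_K\otimes\xi)\ge0$ by \cite{JC}. By \eqref{density} we
conclude that
\begin{equation}\label{perL}
|{\rm Per}(\xi)|^2\ll t^\eps(tH)^{-1/2}L(\tfrac12,\pi_K\otimes\xi)
\qquad\text{for }\om(\xi)\in J_H .
\end{equation}

\subsection{Proof of Proposition \ref{wald}}
Choose a character in $\Xi$ of infinite order that is unramified at all
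finite places and trivial on the signs at infinity. Let $\xi_1$ be its
square. It suffices to treat each of the finitely many cosets
$\{\xi_0\xi_1^n:n\in\Z\}$. Put $\Pi=\pi_K\otimes\xi_0$ and
$\om_n=\om(\xi_0\xi_1^n)$. The $\om_n$ form an arithmetic progression.

The functions $L(s,\Pi\otimes\xi_1^n)$ are self-dual. Their conductor
$q_0$ is bounded and independent of $n$, and their gamma factors are
$\mathcal G(s,\om_n)$, where
\[
\mathcal G(s,\om)=q_0^{s/2}\prod_{\pm,\pm}
\Gamma_\R(s+\delta\pm it\pm i\om)
\]
with a fixed $\delta\in\{0,1\}$. Twisting by an unramified character in
$\Xi$ with trivial signs multiplies the root number by the value of the
character at a fixed ideal. By self-duality this value is $\pm1$. Since
$\xi_1$ is a square, the root number does not depend on $n$. If it is
$-1$, all central values vanish. Otherwise \cite[Theorem 5.3]{IK} gives
\begin{gather*}
L(\tfrac12,\Pi\otimes\xi_1^n)=2\sum_\fa
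\frac{\lm_\Pi(\fa)\xi_1(\fa)^n}{\sqrt{\Na}}V(\Na,\om_n),\\
V(y,\om)=\frac1{2\pi i}\int_{(\eps)}
\frac{\mathcal G(\frac12+z,\om)}{\mathcal G(\frac12,\om)}
y^{-z}e^{z^2}\frac{dz}z ,
\end{gather*}
where $\fa$ runs over the non-zero integral ideals of $K$.

Choose a smooth $w\ge0$ with $w\ge1$ on $J_H$ and $w^{(k)}\ll_kH^{-k}$,
supported where $|\om-t|\le2H$ and $1+|\om-t|\asymp H$. On this support,
for $y\ge1$, Stirling's formula gives
\[
V(y,\om)\ll_k(y/tH)^{-k},\qquad
\partial_\om^kV(y,\om)\ll_kt^{2\eps}H^{-k}.
\]
So we may truncate at $\Na\le t^{1+\eps}H$. Write
$\xi_1(\fa)=e^{i\vartheta(\fa)}$ with $|\vartheta(\fa)|\le\pi$. Poisson
summation in $n$ gives
\begin{equation}\label{first}
\sum_nw(\om_n)L(\tfrac12,\Pi\otimes\xi_1^n)\ll1+t^{2\eps}H
\sum_{\Na\le t^{1+\eps}H}
\frac{|\lm_\Pi(\fa)|}{\sqrt{\Na}\,(1+H|\vartheta(\fa)|)^2}.
\end{equation}

The ideals in one class can be written as $\fa=\beta\mathfrak b^{-1}$
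with $\mathfrak b$ fixed and $\beta\in\mathfrak b$. We may arrange that
$|\beta|\asymp|\beta'|$, where $\beta'$ is the conjugate of $\beta$.
Then $\xi_1(\fa)$ is a constant multiple of
$|\beta/\beta'|^{-i\om(\xi_1)}$. Suppose that $\Na\le Z$ and that
$\vartheta(\fa)$ lies in a given interval of length $1/H$. Then the
lattice point $(\beta,\beta')$ lies in one of $O(1)$ sectors of radius
$O(\sqrt Z)$ and angle $O(1/H)$. It follows that
\[
\sum_{\Na\le Z}(1+H|\vartheta(\fa)|)^{-2}\ll Z/H+\sqrt Z .
\]

We have $\lm_\Pi(\fa)\ll(\Na)^\eps A(\Na)$. By H\"older's inequality and
Lemma \ref{eighth}, the ideals with $Z/2<\Na\le Z$ contribute
\[
\ll t^{O(\eps)}HZ^{-\frac12}Z^{\frac18}(Z/H+\sqrt Z)^{\frac78}
\]
to \eqref{first}. This expression increases with $Z$, and at $Z=tH$ it
is $\ll t^{O(\eps)}(tH)^{1/2}H^{1/8}$. Now \eqref{perL} proves the
proposition.\qed

\subsection{Proof of the second part of Theorem B}
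We have
$\widehat{\chi\phi_g}(\om')=\sum_\om c(\om)\hat\chi(\om'-\om)$, and
$\sum|c(\om)|^2\ll t$ by \eqref{all}. For $H\le t^{4/7}$, the decay of
$\hat\chi$ and Proposition \ref{wald} therefore give
\[
E_H(g)\ll1+\sum_{|\om-t|\le2t^\eps H}|c(\om)|^2\ll t^{1/14+O(\eps)} .
\]
For $H>t^{4/7}$, Proposition \ref{sq} gives the same bound. Cover $\ell$
by finitely many unit segments and apply \eqref{decomp}. We obtain
$p^\ell(\phi)\ll t^{1/14+O(\eps)}$, which is \eqref{closed}.\qed

\section{Restriction to geodesic circles}\label{s-circ}

Here constants may depend on $\rho$. Let $k_\theta\in G$ be the rotation
of $\R^2$ through the angle $\theta$. Every circle of radius $\rho$ in
$Y$ is traced twice by $\theta\mapsto gk_\theta\cdot ie^\rho$,
$0\le\theta\le2\pi$, for some $g\in\Omega$. We now take for $\nu$ the
image of $b(\theta)d\theta$ under $\theta\mapsto k_\theta\cdot ie^\rho$,
where $\|b\|_2=1$.

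\subsection{Spectral density}
The function $\theta\mapsto F_r(v_\theta)$ is obtained from $b$ by
multiplying its $n$-th Fourier coefficient by
\[
c_n(r)=\int_0^{2\pi}e^{\psi(\theta)/2}e^{i(r\psi(\theta)-n\theta)}d\theta,
\qquad\psi(\theta)=-\log(\cosh\rho-\sinh\rho\cos2\theta).
\]
Put $c=2\sinh\rho$. We need the following standard refinement of the
bound used in \cite[Section 5]{Re}: for $r\ge1$,
\begin{equation}\label{airy}
|c_n(r)|^2\ll r^{-1/2}(r^{1/3}+D)^{-1/2},\qquad D=\big||n|-cr\big| .
\end{equation}
To see this, note that the critical points of $\psi'$ are non-degenerate
and its critical values are $\pm c$. Hence $|\psi''|+|\psi'''|\gg1$ and
$|\psi''|^2\gg c-|\psi'|$. By van der Corput's lemma the first
inequality gives $c_n(r)\ll r^{-1/3}$. By the second, at each point
either $|r\psi'-n|\ge D/2$ or $|r\psi''|\gg\sqrt{rD}$. This gives
$c_n(r)\ll D^{-1}+(rD)^{-1/4}$, and \eqref{airy} follows.

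We divide the frequencies of $b$ into the central block
$|n-ct|\le H=\sqrt t$, the blocks $H/2<|n-ct|\le H$ with
$H=2^k\sqrt t\le ct$ and $k\ge1$, the negatives of these blocks, and a
remainder. By \eqref{airy}, \eqref{Ispec} and \eqref{triv}, the
remainder contributes $O(1)$ to $p^\sigma(\phi)$. The negative blocks
are handled by replacing $\phi$ with $\bar\phi$.

So let $b$ have its frequencies in one positive block. In \eqref{Ispec}
we take $r>0$, and only $|r-t|\le t^\eps$ matters. For such $r$,
\begin{equation}\label{Fnorm}
\CM_r(e)\ll\Lambda_H,\qquad
\Lambda_H=\begin{cases}t^{-2/3}&\text{if }H=\sqrt t,\\
(tH)^{-1/2}&\text{if }H>\sqrt t.\end{cases}
\end{equation}

\subsection{Hecke returns}
Let $v_\theta'=dv_\theta/d\theta$, and define a quadratic form on
$M_2(\R)$ by
\[
Q_\theta(x)=c\det x-c|xv_\theta|^2-2\langle xv_\theta,xv_\theta'\rangle .
\]
In the coordinates $y=xv_\theta$, $y'=xv_\theta'$ it is the sum of
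$-c|y|^2$ and a bilinear form in $(y,y')$ of determinant $4+c^2$. So it
is non-degenerate of signature $(2,2)$.

\begin{lem}\label{circloc}
Put $\Delta=t^{\eps-1}H$. For $x\in G$ with $\|x\|\ll1$, and up to a
negligible error,
\[
|\CM_r(x)|\ll\sum_\pm\int_{|Q_\theta(x^{\pm1})|\ll\Delta}
|F_r(v_\theta)|^2\,d\theta .
\]
\end{lem}

\begin{proof}
We may assume $\Delta\le1$. Write $xv_\theta=|xv_\theta|v_{\theta_x}$,
so that $d\theta_x/d\theta=|xv_\theta|^{-2}$. The function
$\Psi_x(\theta)=c(\theta_x-\theta)-2\log|xv_\theta|$ has derivative
$Q_\theta(x)/|xv_\theta|^2$.

Insert the factor $1-\chi(Q_\theta(x)/\Delta)$ in the integral defining
$\CM_r(x)$, and expand both copies of $F_r$ in Fourier series. The
phases are $n\theta_x-n'\theta-2r\log|xv_\theta|$, with
$n,n'=ct+O(H)$. Their derivatives are $t\Psi_x'+O(H)$, of absolute value
$\gg t\Delta$ on the support. Their higher derivatives are $O(t)$, and
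the $k$-th derivative of the amplitude is $O(\Delta^{-k})$. Each
integration by parts gains $(t\Delta^2)^{-1}\le t^{-2\eps}$, so this
part is negligible.

The remaining part is
\[
\ll\int_{|Q_\theta(x)|\le\Delta}
\big(|F_r(v_\theta)|^2+|F_r(v_{\theta_x})|^2\big)d\theta .
\]
Differentiating $\Psi_{x^{-1}}(\theta_x)=-\Psi_x(\theta)$ gives
$|Q_{\theta_x}(x^{-1})|\asymp|Q_\theta(x)|$. A change of variable in the
second term finishes the proof.
\end{proof}

We use a theorem of Eskin, Margulis and Mozes \cite[Theorem 2.3]{EMM}.
Let $Q$ vary in a compact set of real quadratic forms of signature
$(2,2)$ and fixed discriminant, and fix $C$. Then for $Z\ge2$ the number
of $\alpha\in\Z^4$ with $\|\alpha\|\le Z$ and $|Q(\alpha)|\le C$ is
$O(Z^2\log Z)$, uniformly in $Q$. In particular, uniformly in $\theta$
and $g\in\Omega$,
\begin{equation}\label{emm}
\#\{\alpha\in\CO:\ \|\alpha\|\ll Z,\ |Q_\theta(g^{-1}\alpha g)|\ll1\}
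\ll Z^2\log Z .
\end{equation}

\subsection{Proof of Theorem C}
Let $X$ be large and $X\le\mu\le X^2$. By Proposition \ref{linnik} we
may discard $O(1)$ forms and assume that $\phi$ is not
$X^\eps$-lacunary.

Put $M=\max(1,\Delta^{-1/2})$. Let $\beta_m$ be the sign of $\lm(m)$ for
$m\le M$ prime to $q$, and zero otherwise. H\"older's inequality gives
\[
S(M)\le\Big(\sum_m\beta_m\lm(m)\Big)^{6/7}
\Big(\sum_{m\le M}d(m)^8A(m)^8\Big)^{1/7}.
\]
By Lemmas \ref{thick} and \ref{eighth} it follows that
$\sum\beta_m\lm(m)\gg Mt^{-O(\eps)}$. The coefficients \eqref{yn} are
supported on $n\le M^2$ and satisfy $|y_n|\le d(n)M/\sqrt n$.

Insert \eqref{Ispec} and Lemma \ref{circloc} in \eqref{amp}. Quaternion
conjugation permutes $\CO(n)$ and inverts $x=g^{-1}\alpha g/\sqrt n$, so
the two signs in the lemma contribute equally. For fixed $\theta$, the
elements $\alpha$ that occur satisfy $\|\alpha\|\ll\sqrt n$. By the
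choice of $M$ they also satisfy $|Q_\theta(g^{-1}\alpha g)|\ll1$. By
\eqref{emm} and a dyadic decomposition in $n$, the sum of
$|y_n|/\sqrt n$ over these $\alpha$ is $O(M^{1+\eps})$. Integrating over
$\theta$ and $r$, and using \eqref{Fnorm}, we see that the right side of
\eqref{amp} is $O(M^{1+\eps}t\Lambda_H)$. Therefore
\[
\Big|\int\phi(gw)\,d\bar\nu(w)\Big|^2\ll
t^{O(\eps)}\frac{t\Lambda_H}M\ll t^{O(\eps)}(tH)^{1/2}\Lambda_H .
\]
This is $t^{1/12+O(\eps)}$ for the central block and $t^{O(\eps)}$ for
the others. By duality and summation over the $O(\log t)$ blocks,
$p^\sigma(\phi)\ll\mu^{1/24+O(\eps)}$. Since $\eps$ is arbitrary, the
theorem follows.\qed

\end{document}
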